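\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CF}{\mathcal{F}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\cut}{cut}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{ques}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Sharp Clifford--Severi inequalities]{Sharp Clifford--Severi inequalities in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the number of sections of a divisor on a cover of projective space by an average of volumes, with equality for hypersurfaces. On a variety mapped birationally into an abelian variety, this gives a sharp bound for the continuous rank of every divisor. For canonical models whose Albanese map is generically finite and contracts no divisor, we obtain an infinite sequence of sharp Severi inequalities, with constants increasing from $2n!$ to $(n+1)!$. In large dimension, such a variety can violate the inequality of index $d$ only if it is a cover of degree less than $d$.

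The proof filters a direct image sheaf on the Galois closure of a general projection, and counts sections of its Frobenius pullbacks.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Apart from two trivial cases, Clifford's bound $h^0(L)\le\frac12\deg L+1$ for special divisors is attained only on hyperelliptic curves. On a smooth plane curve of large genus $g$, Max Noether's theorem \cite{Har} replaces it by a quadratic bound, roughly $(\deg L)^2/4g$.

In dimension $n$, the role of Clifford's bound is played by the Clifford--Severi inequality $\vol(L)\ge 2n!\,h^0_a(L)$, whose model is a double cover of an abelian variety. In this paper we prove the counterpart of Noether's bound, whose model is a hypersurface. We also prove the intermediate inequalities, whose models are covers of degree $3,4,\dots$.

We work over $\mathbb C$, except in part of Section \ref{counting}. Varieties are projective and irreducible.

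\subsection{Geography above the Severi line}
A minimal $n$-fold $X$ of general type and maximal Albanese dimension satisfies $K_X^n\ge 2n!\,\chi(\omega_X)$. This is due to Pardini \cite{Par} for $n=2$, and to Barja \cite{Bar} and Zhang \cite{Z1} in general. For varieties whose Albanese fibers are curves of genus $g\ge2$, Zhang \cite{Z3} found constants that increase with $g$ towards $2n!$. Thus a small slope $K^n/\chi$ forces a small fiber, in the spirit of Reid's conjecture on surfaces with $K^2<4\chi$.

Much less is known above $2n!$. Barja, Pardini and Stoppino \cite{BPS} obtained the constant $\frac94n!$ when the Albanese map is not composed with an involution, extending the result of Lu and Zuo \cite{LZ} on surfaces. They obtained $\frac52n!$ when the Albanese map is birational onto its image, and they left the optimal constants open. For surfaces with birational Albanese map, Du and Ling \cite{DL} have just proved the sharp inequality $K^2\ge6\chi$ conjectured by Reid.

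We show that the invariant governing this range is a degree.

\begin{defi}\label{defcorr}
Let $a\colon X\to A$ be generically finite onto its image.
\begin{itemize}
\item A \emph{factor} of $a$ is a dominant rational map $X\dashrightarrow X'$ of degree at least two through which $a$ factors.
\item A \emph{symmetric correspondence} of $a$ is a nonempty union of components of $X\times_AX$, each dominating $X$ and none equal to the diagonal, which is stable under the exchange of the two copies of $X$. Its degree is its degree over $X$.
\end{itemize}
\end{defi}

Both notions are birational. A factor of degree $e$ gives a symmetric correspondence of degree $e-1$. A symmetric correspondence of degree one is the graph of a birational involution. For $d\ge2$, put
$$
c(n,d)=n!\,\frac{d\,(d-1)^n}{1^n+2^n+\cdots+(d-1)^n}.
$$
For $n\ge2$ these numbers increase with $d$, and
$$
c(n,2)=2n!,\qquad c(n,3)=\frac{3n!}{1+2^{-n}},\qquad \lim_{d\to\infty}c(n,d)=(n+1)!.
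$$

\begin{theorem}\label{geography}
Let $X$ be an $n$-fold with canonical singularities and $K_X$ ample. Suppose that its Albanese map $a$ is generically finite onto its image and contracts no divisor. Let $d\ge2$.
\begin{itemize}
\item[(1)] If every symmetric correspondence of $a$ has degree at least $d-1$, then
$$
K_X^n\ge c(n,d)\,\chi(\omega_X).
$$
\item[(2)] The same inequality holds if $a$ has no factor of degree less than $d$ and $n\ge n_0(d)$, where $n_0(d)$ depends only on $d$.
\item[(3)] For every $n$, if $a$ has no factor of degree less than $d$, then
$$
K_X^n\ge n!\left(\frac1d+\frac2{n+1}\right)^{-1}\chi(\omega_X).
$$
\end{itemize}
The constant in (1) and (2) is attained for all $n\ge2$ and $d\ge2$.
\end{theorem}

For these varieties, the optimal constant in the absence of an involution is therefore $3n!/(1+2^{-n})$. In the birational case it is $(n+1)!$. If $\chi(\omega_X)>0$ and the slope is at most $(n+1)!-\varepsilon$, there is a symmetric correspondence of degree bounded in terms of $n$ and $\varepsilon$.

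Part (3) is an explicit structure theorem. If $K_X^n=s\,n!\,\chi(\omega_X)$ with $0<s<\frac{n+1}2$, then $a$ has a factor of degree at most
$$
\frac{s\,(n+1)}{n+1-2s}.
$$
This bound tends to $s$ as $n$ grows.

\subsection{The Clifford--Severi inequality for arbitrary divisors}
Theorem \ref{geography} comes from a result with no assumption on contracted divisors. Let $X$ be smooth of dimension $n$, and let $a\colon X\to A$ be a morphism to an abelian variety, generically finite onto its image. The continuous rank \cite{Bar} of a divisor $L$ is
$$
h^0_a(L)=\min\{h^0(X,\CO_X(L)\otimes a^*\alpha)\mid\alpha\in\Pic^0(A)\}.
$$

\begin{defi}
For a prime divisor $E$ contracted by $a$, let $k_E$ be the least order of vanishing along $E$ of the forms $a^*\eta$, where $\eta\in H^0(A,\Omega_A^n)$. Set
$$
E_a=\sum_Ek_EE,\qquad K_a=K_X-E_a.
$$
For a big divisor $L$, set
$$
\tau(L)=\frac1{n\vol(L)}\,\frac{d}{dt}\Big|_{t=0}\vol(L+tK_a).
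$$
\end{defi}

The $k_E$ are Mather discrepancies when $a$ is birational onto its image; see \cite{dFEI}. The class $K_a$ is effective, and it equals $K_X$ when $a$ is finite. We have $\tau(L)\ge r$ whenever $K_a-rL$ is pseudo-effective. If $L$ is nef, then $\tau(L)=L^{n-1}K_a/L^n$.

\begin{theorem}\label{main}
Let $X$ and $a$ be as above.
\begin{itemize}
\item[(1)] If $a$ is birational onto its image, then every divisor $L$ on $X$ satisfies
$$
h^0_a(L)\le\frac1{n!}\int_0^1\vol(L-tK_a)\,dt.
$$
In particular, $\vol(L)\ge\tau(L)\,(n+1)!\,h^0_a(L)$ when $L$ is big.
\item[(2)] For any $a$, let $L$ be big with $\tau(L)\ge1$. Then the three assertions of Theorem \ref{geography} hold with $\vol(L)$ and $h^0_a(L)$ in place of $K_X^n$ and $\chi(\omega_X)$.
\end{itemize}
\end{theorem}

For a curve of genus $g\ge2$ and $0\le\deg L\le 2g-2$, the integral in (1) is $(\deg L)^2/(4g-4)$. Equality in (1) occurs on ample divisors of abelian varieties.

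\begin{remark}\label{limits}
We do not prove $\vol(K_X)\ge(n+1)!\,\chi(\omega_X)$ for \emph{every} variety with birational Albanese map. When a divisor of the canonical model is contracted, we obtain it only with the factor $\tau(K_X)\le1$ on the right. Another substitute is given in Section \ref{contracted}. For such varieties our results do not supersede \cite{BPS} or \cite{DL}.
\end{remark}

\subsection{A Noether inequality for covers of projective space}
The basic estimate does not require irregularity. For $1\le j\le n$, let $e_j$ be the Euclidean volume of
$$
\{x\in[0,1]^n\mid j-1\le x_1+\cdots+x_n\le j\}.
$$
Thus $\sum e_j=1$, and the $n!\,e_j$ are the Eulerian numbers.

\begin{theorem}\label{noether}
Let $X$ be a smooth $n$-fold, and let $\pi\colon X\to\PP^n$ be a surjective morphism of degree $N\ge2$ with doubly transitive monodromy. Let $H$ be the pullback of a hyperplane, and let $R$ be the part of the ramification divisor that is not contracted by $\pi$. Then every divisor $L$ satisfies
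$$
\sum_{j=1}^ne_j\,h^0(X,L-jH)\le\frac1{n!\,N}\sum_{k=0}^{N-1}\vol\Big(L-\frac{k}{N-1}R\Big).
$$
\end{theorem}

By general projection, this applies to every smooth $X\subset\PP^r$ of degree $N\ge2$, with $R\sim K_X+(n+1)H$. It is an equality when $X$ is a hypersurface and $L$ is a multiple of $H$. Taking $L=R$ gives a bound of Castelnuovo type:
$$
\big(K_X+(n+1)H\big)^n\ge c(n,N)\,h^0(X,K_X+H).
$$

\subsection{Idea of the proof}
Order the $N$ sheets of $\pi$. A section of $L$ that vanishes on some sheets must vanish on the next sheet wherever that sheet meets them. On the Galois closure of $\pi$, this filters the pullback of $\pi_*\CO_X(L)$ by sheaves of rank one. Symmetry and the concavity of $\vol^{1/n}$ bound their volumes by volumes on $X$.

Passing to the Galois closure multiplies volumes by its degree, but it need not multiply the number of sections. It does so asymptotically after Frobenius pullback, and we therefore count in positive characteristic.

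For general monodromy the resulting bound depends on the order of the sheets. A random order gives Theorem \ref{geography}(1). A greedy order gives (3), and leads to (2).

\subsection{Comparison with other methods}
The inequalities in \cite{Bar,BPS,Z1,Z3} are proved by cutting down to curves. We do not use induction on the dimension. We do share with these papers Pardini's covering trick \cite{Par}.

Du and Ling \cite{DL} also use a general projection and the divisor along which two sheets meet. They combine its self-intersection with Noether's formula for surfaces, and a local analysis lets them treat contracted curves.

Our filtration is a form of Newton interpolation, familiar from secant bundles on symmetric products of curves \cite{Mat}. Reduction modulo $p$ was used for slope inequalities in \cite{Z2}. The greedy order is the maximum adjacency order of Nagamochi and Ibaraki \cite{NI}. Lemma \ref{block} is a weighted version of Mader's argument for vertex-transitive graphs \cite{Mad}.

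\subsection{Notation and conventions}\label{notation}
Numerical equivalence is written $\equiv$, and $x_+=\max\{x,0\}$. We use the following facts on a smooth $n$-fold.
\begin{itemize}
\item[(V1)] The volume is a continuous function on $N^1(X)_{\mathbb R}$, homogeneous of degree $n$. It does not decrease when a pseudo-effective class is added \cite[\S2.2.C]{Laz}. A generically finite surjective pullback multiplies it by the degree \cite{Kur}.
\item[(V2)] The function $\vol^{1/n}$ is concave and differentiable on the big cone \cite{BFJ,LM}.
\item[(V3)] In any characteristic, $\vol(D)=\lim_m n!\,h^0(mD)/m^n$ \cite{LM}.
\end{itemize}
Let $L$ be big, and let $\ell$ be the differential of $\frac1n\log\vol$ at $L$. By (V1) and (V2), the linear form $\ell$ is nonnegative on pseudo-effective classes, $\ell(L)=1$, and
\begin{equation}\label{tangent}
\vol(D)\le\vol(L)\,\ell(D)_+^n\qquad\text{for every class }D.
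\end{equation}
By definition, $\tau(L)=\ell(K_a)$.

We also use that a general linear projection of a possibly singular $n$-fold $Y\subset\PP^r$ onto $\PP^n$ has the full symmetric group as monodromy. This is the uniform position theorem \cite[Chapter III, \S1]{ACGH}, applied to a general pencil of hyperplanes on a general curve section.

\subsection{Structure of the paper}
Section \ref{counting} compares sections and volumes across a cover. Section \ref{galois} constructs the filtration and proves Theorem \ref{noether}. Section \ref{orders} chooses the order of the sheets. Theorems \ref{main} and \ref{geography} are proved in Section \ref{proofs}. Section \ref{examples} contains the extremal examples, and Section \ref{question} states what remains open.

\section{Sections and volumes under covers}\label{counting}

\begin{lemma}\label{average}
Let $p\colon Z\to X$ be a generically finite surjective morphism of smooth varieties. Suppose that a group $\Gamma$ of order $\deg p$ acts faithfully on $Z$ over $X$. Then every $\QQ$-divisor $D$ on $Z$ satisfies
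$$
\vol(D)\le\deg p\cdot\vol\Big(\frac{p_*D}{\deg p}\Big).
$$
\end{lemma}

\begin{proof}
We may assume that $D$ is big. Let $D'$ be the average of its translates by $\Gamma$. Then $\vol(D)\le\vol(D')$ by (V2).

Put $B=p_*D/\deg p$. The divisors $D'$ and $p^*B$ are $\Gamma$-invariant and have the same pushforward. The group $\Gamma$ is transitive on the prime divisors dominating a given prime divisor of $X$. Hence $D'\le p^*B+E$ for some effective divisor $E$ contracted by $p$. This $E$ is exceptional over the Stein factorization of $p$. Therefore
$$
\vol(D')\le\vol(p^*B+E)=\vol(p^*B)=\deg p\cdot\vol(B).\qedhere
$$
\end{proof}

In characteristic $p$, we write $F$ for the $e$-th iterate of the absolute Frobenius, and $q=p^e$. The next lemma is a standard use of Castelnuovo--Mumford regularity. It controls the jump of the volume under reduction modulo $p$.

\begin{lemma}\label{uniform}
Let $Z$ be a smooth $n$-fold over an algebraically closed field of characteristic $p>0$, and let $B$ be very ample. Then every divisor $D$ satisfies
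$$
\vol(D)\le n!\,h^0\big(Z,D+K_Z+(n+1)B\big).
$$
\end{lemma}

\begin{proof}
Put $B'=K_Z+(n+1)B$. For $e\gg0$ and $1\le i\le n$, Serre vanishing gives
$$
H^i\big(Z,(F_*\omega_Z)((n+1-i)B)\big)=H^i\big(Z,\omega_Z(q(n+1-i)B)\big)=0.
$$
So $(F_*\omega_Z)((n+1)B)$ is globally generated. By duality this sheaf is $\mathcal Hom(F_*\CO_Z,\CO_Z(B'))$. As $F_*\CO_Z$ is locally free of rank $q^n$, it embeds in $\CO_Z(B')^{\oplus q^n}$. Tensoring with $\CO_Z(D)$ gives $h^0(qD)\le q^nh^0(D+B')$. Now apply (V3).
\end{proof}

\begin{prop}\label{count}
Let $Z$ be a smooth complex $n$-fold and $\rho\colon Z\to\PP^n$ a surjective morphism. Let $\CE$ be a torsion-free coherent sheaf on $\PP^n$, and let $\rho^*\CE\to\CF$ be a map of coherent sheaves that is generically an isomorphism. Suppose that $\CF$ has a filtration whose successive quotients are subsheaves of line bundles $\CO_Z(M_1),\dots,\CO_Z(M_N)$. Then
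$$
\sum_{j=1}^ne_j\,h^0(\PP^n,\CE(-j))\le\frac1{n!\deg\rho}\sum_{i=1}^N\vol(M_i).
$$
\end{prop}

\begin{proof}
Put $\delta=\deg\rho$. Choose $b>0$ and sections $u_1,\dots,u_\delta$ of $\rho^*\CO(b)$ that form a basis of the generic stalk of $(\rho_*\CO_Z)(b)$. Choose $B$ very ample on $Z$, and put $B'=K_Z+(n+1)B$. Fix an integer $m>0$.

Spread these data out over a finitely generated $\ZZ$-algebra. Specialize to a general closed point, and extend the residue field to an uncountable algebraically closed field of characteristic $p$. By generic flatness, $Z$ stays smooth and irreducible, and the stated properties of $\CE$, $\CF$, the filtration, the $u_\nu$ and $B$ persist. We may also assume that the finitely many numbers $h^0(\CE(-j))$, $1\le j\le n$, and $h^0(mM_i+B')$ are unchanged. We now work on this reduction and write $\vol_p$ for its volume function.

Frobenius is flat on a smooth variety, so $F^*\CE$ is torsion-free. Since Frobenius commutes with $\rho$, there is a map
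$$
H^0(\PP^n,F^*\CE)^{\oplus\delta}\longrightarrow H^0\big(Z,F^*\CF\otimes\rho^*\CO(b)\big),\qquad(s_\nu)\longmapsto\sum_\nu u_\nu\,\rho^*s_\nu .
$$
It is injective, as one sees at the generic point. By flatness again, $F^*\CF$ is filtered by subsheaves of the $\CO_Z(qM_i)$. The fixed twist $\rho^*\CO(b)$ changes $h^0(qM_i)$ by $O(q^{n-1})$. Hence
\begin{equation}\label{upper}
\delta\,h^0(F^*\CE)\le\frac{q^n}{n!}\sum_i\vol_p(M_i)+o(q^n).
\end{equation}

The monomials with all exponents less than $q$ form a basis of the polynomial ring over its subring of $q$-th powers. It follows that $F_*\CO_{\PP^n}=\bigoplus_{j=0}^n\CO(-j)^{\oplus m_j}$, where $m_j$ counts the $x\in\{0,\dots,q-1\}^n$ with $(j-1)q<\sum x_i\le jq$. The projection formula gives
\begin{equation}\label{lower}
h^0(F^*\CE)=\sum_{j=0}^nm_j\,h^0(\CE(-j))=q^n\sum_{j=1}^ne_j\,h^0(\CE(-j))+o(q^n).
\end{equation}
Compare \eqref{upper} and \eqref{lower} as $q\to\infty$, and apply Lemma \ref{uniform} to $mM_i$. We get
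$$
\delta\sum_{j=1}^ne_j\,h^0(\CE(-j))\le\sum_i\frac{\vol_p(M_i)}{n!}\le\sum_i\frac{h^0(mM_i+B')}{m^n}.
$$
The two outer terms have the same values over $\mathbb C$. So the inequality between them holds over $\mathbb C$ for every $m$. Let $m\to\infty$.
\end{proof}

\section{The filtration on the Galois closure}\label{galois}

Let $X$ be a smooth $n$-fold and $\pi\colon X\to\PP^n$ a surjective morphism of degree $N\ge2$. Let $H$ and $R$ be as in Theorem \ref{noether}. We make no assumption on the monodromy group $G$, which acts transitively on $I=\{1,\dots,N\}$.

\subsection{The construction}
Over the open set where $\pi$ is finite and \'etale, consider the space of enumerations $(x_1,\dots,x_N)$ of the fibers. Choose a connected component. Its stabilizer in the symmetric group is $G$. Let $Z$ be a $G$-equivariant resolution of its closure in $X^N$.

We obtain projections $p_i\colon Z\to X$, permuted by $G$. The morphism $\rho=\pi\circ p_i$ does not depend on $i$, and $\deg\rho=|G|=N\deg p_i$. The stabilizer of $i$ acts on $Z$ over $p_i$, so Lemma \ref{average} applies to $p_i$. The orbits of $G$ on pairs $(i,j)$ correspond, through the images of $(p_i,p_j)$, to the components of $X\times_{\PP^n}X$ that dominate $X$.

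For $i\ne j$, let $\mathcal J_{ij}\subset\CO_Z$ be the ideal of the subscheme $\{p_i=p_j\}$. Define
$$
D_{ij}=\sum_E\operatorname{ord}_E(\mathcal J_{ij})\,E,\qquad R_{ij}=\frac{p_{i*}D_{ij}}{\deg p_i},
$$
where $E$ runs over the prime divisors of $Z$ not contracted by $\rho$.

\begin{prop}\label{key}
The effective $\QQ$-divisors $R_{ij}$ on $X$ have the following properties.
\begin{itemize}
\item[(1)] $R_{ij}=R_{ji}=R_{g(i)g(j)}$ for all $g\in G$.
\item[(2)] $\sum_{j\ne i}R_{ij}=R$ for every $i$.
\item[(3)] For every divisor $L$ on $X$ and every total order $\prec$ on $I$,
$$
\sum_{j=1}^ne_j\,h^0(X,L-jH)\le\frac1{n!\,N}\sum_{i\in I}\vol\Big(L-\sum_{j\prec i}R_{ij}\Big).
$$
\end{itemize}
\end{prop}

\begin{proof}
The maps $p_i$ and $p_j$ have the same degree and agree on the support of $D_{ij}=D_{ji}$. Hence $R_{ij}=R_{ji}$. The construction is $G$-equivariant, so (1) follows.

Let $E\subset Z$ be a prime divisor not contracted by $\rho$. Over a small analytic neighborhood of a general point of $\rho(E)$, both $\pi$ and $\rho$ are finite and branched at most along $\rho(E)=\{y_1=0\}$. There $X$ is a disjoint union of pieces, on each of which $\pi$ has the form
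$$
(z,y_2,\dots,y_n)\longmapsto(z^r,y_2,\dots,y_n).
$$
Near a general point of $E=\{t=0\}$, the map $\rho$ has the same form with $y_1=t^m$. Each $p_i$ maps into one of the pieces by $z=z_i:=\zeta_it^{m/r}$, where $\zeta_i^r=1$. This identifies $I$ with the set of pairs formed by a piece and such a root of unity.

Thus $\operatorname{ord}_ED_{ij}=\operatorname{ord}_E(z_i-z_j)=m/r$ if $i$ and $j$ belong to the same piece, and $\operatorname{ord}_ED_{ij}=0$ otherwise. Consequently
$$
\sum_{j\ne i}\operatorname{ord}_ED_{ij}=(r-1)\frac mr=\operatorname{ord}_E(p_i^*R).
$$
A component of $p_i^*R$ contracted by $\rho$ is also contracted by $p_i$, because $\pi$ contracts no component of $R$. Pushing forward by $p_i$ proves (2).

For (3), put $\CE=\pi_*\CO_X(L)$. Let $\CF$ be the image of the evaluation map
$$
\rho^*\CE\longrightarrow\bigoplus_{i\in I}p_i^*\CO_X(L),
$$
which is generically an isomorphism. Let $\CF_i\subset\CF$ consist of the sections whose components of index $j\prec i$ vanish. These subsheaves filter $\CF$, and the successive quotients are the images of the maps $\CF_i\to p_i^*\CO_X(L)$. We claim that the $i$-th image lies in $\CO_Z(M_i)$, where
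$$
M_i=p_i^*L-\sum_{j\prec i}D_{ij}.
$$

It suffices to check this at a general point of each $E$ as above. Trivialize $L$ on the piece of $i$. The summand of $\CE$ belonging to this piece has the basis $1,z,\dots,z^{r-1}$. So a local section of $\rho^*\CE$ determines a polynomial $f(z)$ with coefficients in $\CO_Z$, and its component of index $j$ is $f(z_j)$ for each $j$ in this piece. Suppose that $f(z_j)=0$ for all such $j\prec i$. Then $f$ is divisible by the monic polynomial $\prod(z-z_j)$, taken over these $j$. Hence $f(z_i)$ is divisible by $\prod(z_i-z_j)$, which proves the claim.

Lemma \ref{average} gives $\vol(M_i)\le\deg p_i\cdot\vol(L-\sum_{j\prec i}R_{ij})$. Now (3) follows from Proposition \ref{count}.
\end{proof}

\subsection{Proof of Theorem \ref{noether}}
If $G$ is doubly transitive, parts (1) and (2) of Proposition \ref{key} give $R_{ij}=R/(N-1)$ for all $i\ne j$. Part (3) is then the required inequality.\qed

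\section{Ordering the sheets}\label{orders}

Let a group $G$ act transitively on a set $I$ of $N$ elements. For $i\ne j$, let $w_{ij}=w_{ji}\ge0$ be $G$-invariant weights with $\sum_{j\ne i}w_{ij}=1$ for each $i$. For a total order $\prec$ on $I$, put
$$
x_i=\sum_{j\prec i}w_{ij},\qquad\Phi(\prec)=\frac1N\sum_{i\in I}(1-x_i)^n.
$$
We want to make $\Phi$ small. The target value is
$$
\frac{n!}{c(n,d)}=\frac1d\sum_{k=0}^{d-1}\Big(1-\frac k{d-1}\Big)^n.
$$

\subsection{Random orders}

\begin{lemma}\label{random}
If $w_{ij}\le\frac1{d-1}$ for all $i\ne j$, then some order satisfies $\Phi\le n!/c(n,d)$.
\end{lemma}

\begin{proof}
Choose the order uniformly at random, and fix $i$. The expectation of $(1-x_i)^n$ is a convex function of the vector $(w_{ij})_{j\ne i}$ on the polytope
$$
0\le w_{ij}\le\frac1{d-1},\qquad\sum_jw_{ij}=1.
$$
It is therefore largest at a vertex. At a vertex, $d-1$ coordinates equal $\frac1{d-1}$ and the others vanish. The number of these $d-1$ indices that precede $i$ is uniformly distributed on $\{0,\dots,d-1\}$. So the expectation is at most $n!/c(n,d)$. Average over $i$.
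\end{proof}

\subsection{Greedy orders}
A \emph{block} is a subset $S\subset I$ with $|S|\ge2$ such that each translate $gS$ is equal to $S$ or disjoint from it. For any subset $S$, write $\cut(S)=\sum_{i\in S,\,j\notin S}w_{ij}$.

\begin{lemma}\label{block}
Every nonempty set with cut less than $1$ contains a block with cut less than $1$.
\end{lemma}

\begin{proof}
Let $S$ be a minimal nonempty subset with $\cut(S)<1$. Single points have cut $1$, so $|S|\ge2$. Suppose that a translate $S'\ne S$ meets $S$. Then $S\setminus S'$ and $S'\setminus S$ are nonempty proper subsets of $S$ and $S'$. By minimality each has cut at least $1$. But comparing the contributions of each pair $\{i,j\}$ gives
$$
\cut(S\setminus S')+\cut(S'\setminus S)\le\cut(S)+\cut(S')<2,
$$
a contradiction.
\end{proof}

\begin{lemma}\label{greedy}
If every nonempty set with fewer than $d$ elements has cut at least $1$, then some order satisfies $\Phi\le\frac1d+\frac2{n+1}$.
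\end{lemma}

\begin{proof}
Start anywhere. At each step, choose a remaining element whose total weight to the elements already chosen is largest.

Fix $t>0$, and let $s(t)$ be the number of $i$ with $x_i<t$. These elements include the first one. They divide $I$ into $s(t)$ intervals, each beginning with one of them. By the greedy rule, every element of an interval has total weight less than $t$ to the union of the earlier intervals. So the cuts of all the intervals add up to at most $2tN$.

It follows that at most $2tN$ intervals have fewer than $d$ elements. At most $N/d$ intervals have $d$ or more. Thus $s(t)/N\le\frac1d+2t$, and
$$
\Phi=\int_0^1n(1-t)^{n-1}\frac{s(t)}N\,dt\le\frac1d+\frac2{n+1}.\qedhere
$$
\end{proof}

\begin{prop}\label{noblocks}
Suppose that there is no block with fewer than $d$ elements. Then some order satisfies $\Phi\le\frac1d+\frac2{n+1}$. If $n\ge n_0(d)$, then some order satisfies $\Phi\le n!/c(n,d)$.
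\end{prop}

\begin{proof}
The first assertion follows from Lemmas \ref{block} and \ref{greedy}. In the rest of the proof, ``$n$ large'' depends only on $d$.

Suppose that every nonempty set with at most $d$ elements has cut at least $1$. For $n$ large, Lemma \ref{greedy} gives
$$
\Phi\le\frac1{d+1}+\frac2{n+1}\le\frac1d\le\frac{n!}{c(n,d)}.
$$

Otherwise Lemma \ref{block} gives a block $S$ with $|S|=d$ and $\cut(S)<1$. Its translates partition $I$. Each element has the same total weight $\eta=\cut(S)/d<1/d$ to the outside of its translate. Put $u=\frac1{d-1}$. By Lemma \ref{random}, we may assume that the largest weight is $u+\gamma$ with $\gamma>0$. In particular $d\ge3$.

Join the pairs of weight $u+\gamma$ by edges. Since $u>\eta$, each edge lies within a translate of $S$. The connected components of this graph are blocks, so they are exactly the translates of $S$. Order each translate so that every element except the first is joined to an earlier one.

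Now list the translates one after another. Reversing the list, while keeping the order inside each translate, replaces $x_i$ by $\eta-x_i$ for each first element $i$. We may therefore assume that $x_i$ has mean at least $\eta/2$ over the first elements. Then $(1-x_i)^n$ has mean at most $1-\eta/2$ over them.

If $i$ has $k\ge1$ predecessors in its translate, then $x_i\ge u+\gamma$ and $1-x_i\le\eta+(d-1-k)(u+\gamma)$. With $b=1-u$, we obtain
\begin{equation}\label{blockbound}
d\,\Phi\le1-\frac\eta2+\sum_{k=1}^{d-1}\min\{b-\gamma,\ 1-ku+\eta+d\gamma\}^n.
\end{equation}
We must bound this by $1+\sum_{k=1}^{d-1}(1-ku)^n$. Put $\varepsilon=u/4d$.

If $\eta\ge\varepsilon$ or $\gamma\ge\varepsilon$, then $(d-1)(b-\gamma)^n\le\eta/2+b^n$ for $n$ large. So $d\,\Phi\le1+b^n$, which suffices.

If both are less than $\varepsilon$, then $\eta+d\gamma\le u/2$. The term $k=1$ in \eqref{blockbound} is at most $b^n-\gamma b^{n-1}$. Each term with $k\ge2$ is at most
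$$
(1-ku)^n+n(\eta+d\gamma)\big(1-\tfrac32u\big)^{n-1}.
$$
Since $0<1-\frac32u<b<1$, for $n$ large we have
$$
dn(\eta+d\gamma)\big(1-\tfrac32u\big)^{n-1}\le\frac\eta2+\gamma b^{n-1}
$$
for all $\eta,\gamma\ge0$. This gives the required bound.
\end{proof}

\section{Proof of main results}\label{proofs}

\subsection{Covers and projections}
Let $X$ and $a$ be as in Theorem \ref{main}. After a translation, we may replace $A$ by the abelian subvariety generated by the differences of points of $a(X)$. This changes neither $h^0_a$ nor $K_a$. The map $H_1(X,\ZZ)\to H_1(A,\ZZ)$ then has finite cokernel.

Let $k$ be a prime larger than the order of this cokernel and than the degree $\deg a$ of $X\to a(X)$. Let $X_k$ be the pullback of $X$ under multiplication by $k$ on $A$, with maps
$$
\phi\colon X_k\to X,\qquad a_k\colon X_k\to A.
$$
Then $X_k$ is connected, and $\phi$ is \'etale and Galois of degree $k^{2\dim A}$. The sheaf $\phi_*\CO_{X_k}$ is a sum of line bundles $a^*\alpha$ with $\alpha\in\Pic^0(A)$. Hence
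\begin{equation}\label{rank}
h^0(X_k,\phi^*L)\ge\deg\phi\cdot h^0_a(L).
\end{equation}
Multiplication by $k$ acts on $H^0(A,\Omega_A^n)$ by a nonzero scalar, so $E_{a_k}=\phi^*E_a$.

Fix a very ample divisor $\Theta$ on $A$, and put $\theta=a^*\Theta$. Embed $A$ by $|k\Theta|$. The variety $Y_k=a_k(X_k)$ then has degree $N_Y\ge k^n$. Let $\pi\colon X_k\to\PP^n$ be the composite of $a_k$ with a general linear projection $Y_k\to\PP^n$. We use the notation of Section \ref{galois} for $\pi$. Thus
$$
N=N_Y\deg a,\qquad H\equiv\tfrac1k\phi^*\theta.
$$

\begin{lemma}\label{ramification}
We have $R\sim\phi^*K_a+(n+1)H$.
\end{lemma}

\begin{proof}
The projection is finite on $Y_k$, so $\pi$ and $a_k$ contract the same divisors. Before choosing the projection, fix a general point $x$ on each of them. Near $x$, the image of $a_k^*\Omega^n_A\to\omega_{X_k}$ is $\omega_{X_k}(-E_{a_k})$.

The Jacobian of $\pi$ is the image of a local $n$-form on $A$, pulled back from $\PP^n$. Its value at $a_k(x)$ is a general decomposable covector, because $k\Theta$ is very ample. Decomposable covectors span, so the Jacobian generates $\omega_{X_k}(-E_{a_k})$ at $x$. Hence the contracted part of the ramification divisor is $E_{a_k}$. The whole ramification divisor is linearly equivalent to $K_{X_k}+(n+1)H$.
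\end{proof}

\begin{lemma}\label{monodromy}
Fix $d\ge2$, and let $k$ be sufficiently large.
\begin{itemize}
\item[(1)] Suppose that every symmetric correspondence of $a$ has degree at least $d-1$. Then for all $i\ne j$ there are at least $d-1$ indices $j'\ne i$ with $R_{ij'}=R_{ij}$.
\item[(2)] If $a$ has no factor of degree less than $d$, then $G$ has no block with fewer than $d$ elements.
\end{itemize}
\end{lemma}

\begin{proof}
For $i\ne j$, let $\Gamma_{ij}\subset X_k\times X_k$ be the image of $(p_i,p_j)$. Its degree over $X_k$ is the size of the orbit of $j$ under the stabilizer of $i$.

Suppose that $a_kp_i\ne a_kp_j$. The monodromy of $Y_k\to\PP^n$ is doubly transitive. So $\Gamma_{ij}$ dominates the variety of ordered pairs of distinct points in its fibers, which has degree $N_Y(N_Y-1)$ over $\PP^n$. Therefore, for $k$ large,
\begin{equation}\label{far}
\deg(\Gamma_{ij}/X_k)\ge\frac{N_Y-1}{\deg a}\ge d.
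\end{equation}

The other $\Gamma_{ij}$ are the dominant components of
$$
X_k\times_AX_k=(X\times_AX)\times_XX_k
$$
different from the diagonal. Each dominant component of $X\times_AX$ has degree less than $k$ over $X$, hence prime to $\deg\phi$. Its pullback to $X_k$ thus has a single dominant component. So the dominant components of the two fiber products are in bijection, compatibly with degrees and with transposition.

Under the hypothesis of (1), it follows in both cases that $\Gamma_{ij}\cup\Gamma_{ji}$ has degree at least $d-1$ over $X_k$. Thus at least $d-1$ pairs $(i,j')$ lie in the orbit of $(i,j)$ or of $(j,i)$. Proposition \ref{key}(1) now gives (1).

For (2), let $S$ be a block with $|S|<d$. If $i,j\in S$, the orbit of $j$ under the stabilizer of $i$ lies in $S$. So $a_kp_i=a_kp_j$ by \eqref{far}. The translates of $S$ therefore define an equivalence relation on the general fibers of $a_k$, with classes of size $|S|$. Its graph is a union of dominant components of $X_k\times_AX_k$, and so comes from $X\times_AX$. The map $\phi$ identifies the fibers of $a_k$ with fibers of $a$. We obtain a monodromy-invariant partition of a general fiber of $a$ into sets of size $|S|$. By Galois theory, $a$ has a factor of degree $|S|$.
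\end{proof}

\subsection{Proof of Theorem \ref{main}}
Put $T_{ij}=\phi_*R_{ij}/\deg\phi$. These are effective $\QQ$-divisors on $X$. By Lemma \ref{ramification},
$$
\sum_{j\ne i}T_{ij}\equiv K_a+\frac{n+1}k\,\theta .
$$
Apply Proposition \ref{key}(3) to $\phi^*L+nH$. Its left side is at least $h^0(X_k,\phi^*L)$. Using \eqref{rank} on the left and Lemma \ref{average} for $\phi$ on the right, we find that for every order $\prec$,
\begin{equation}\label{master}
n!\,h^0_a(L)\le\frac1N\sum_{i\in I}\vol\Big(L+\frac nk\,\theta-\sum_{j\prec i}T_{ij}\Big).
\end{equation}

Suppose that $a$ is birational onto its image. Then so is $a_k$, and $G$ is the symmetric group. All the $T_{ij}$ are equal, and the right side of \eqref{master} is
$$
\frac1N\sum_{r=0}^{N-1}\vol\Big(L+\frac nk\,\theta-\frac r{N-1}\Big(K_a+\frac{n+1}k\,\theta\Big)\Big).
$$
As $k\to\infty$, also $N\to\infty$. The volume is uniformly continuous on compact sets, so this sum tends to $\int_0^1\vol(L-tK_a)\,dt$. If $L$ is big and $\tau=\tau(L)>0$, then \eqref{tangent} bounds the integral by
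$$
\vol(L)\int_0^1(1-\tau t)_+^n\,dt\le\frac{\vol(L)}{(n+1)\tau}.
$$
The last assertion of (1) is trivial when $\tau=0$. This proves (1).

For (2), let $\ell$ be the linear form attached to $L$ in Section \ref{notation}. Put
$$
\tau_k=\ell\Big(K_a+\frac{n+1}k\,\theta\Big)\ge1,\qquad w_{ij}=\frac{\ell(T_{ij})}{\tau_k}.
$$
These weights are as in Section \ref{orders}. By \eqref{tangent} and \eqref{master},
$$
\frac{n!\,h^0_a(L)}{\vol(L)}\le\frac1N\sum_{i\in I}\Big(1+\frac{n\,\ell(\theta)}k-\tau_kx_i\Big)_+^n\le\Phi(\prec)+O(1/k),
$$
where the error term does not depend on the order.

Suppose that every symmetric correspondence of $a$ has degree at least $d-1$. Then $w_{ij}\le\frac1{d-1}$ by Lemma \ref{monodromy}(1), and we choose the order by Lemma \ref{random}. Suppose instead that $a$ has no factor of degree less than $d$. Then Lemma \ref{monodromy}(2) lets us choose the order by Proposition \ref{noblocks}. Letting $k\to\infty$ gives the three inequalities.\qed

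\subsection{Proof of Theorem \ref{geography}}
Let $\sigma\colon X'\to X$ be a resolution, and put $a'=a\circ\sigma$. The divisor $K_{X'}-\sigma^*K_X$ is effective and $\sigma$-exceptional. So is $E_{a'}$, because $a$ contracts no divisor. Hence
$$
\vol(K_{X'}+sE_{a'})=K_X^n\qquad\text{for all }s\ge0.
$$
For $L=K_{X'}$ this gives $\ell(E_{a'})=0$, that is, $\tau(K_{X'})=1$.

Canonical singularities are rational, so $\chi(\omega_X)=\chi(\omega_{X'})$. By generic vanishing \cite{GL}, the higher cohomology of $\omega_{X'}\otimes a'^*\alpha$ vanishes for general $\alpha$. Thus $\chi(\omega_{X'})=h^0_{a'}(K_{X'})$, and Theorem \ref{main}(2) applies. Sharpness is shown in Section \ref{covers}.\qed

\section{Examples and further remarks}\label{examples}

\subsection{Covers of degree $d$}\label{covers}
Let $M$ be very ample on an abelian variety $A$ of dimension $n\ge2$. Choose general sections $s\in H^0((d-1)M)$ and $t\in H^0(dM)$. In the total space of $\CO_A(M)$, with tautological coordinate $z$, define $X$ by
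$$
z^d+sz+t=0.
$$
It is smooth by Bertini's theorem, and $a\colon X\to A$ is finite of degree $d$.

Near a common zero of $s$ and $t$, these two functions are part of a coordinate system. Two distinct roots $z,z'$ determine $s$ and $t$ by weighted homogeneous polynomials. So the local space of ordered pairs of distinct roots is connected. Hence $X$ is connected and the monodromy is doubly transitive. In particular, $a$ has no factor of degree less than $d$, and its only symmetric correspondence has degree $d-1$.

We have $a_*\CO_X=\bigoplus_{k=0}^{d-1}\CO_A(-kM)$ and $K_X=(d-1)a^*M$. Thus $h^1(\CO_X)=n$. Since $a$ has a fiber consisting of one point, it is the Albanese map. Finally,
$$
K_X^n=d(d-1)^nM^n,\qquad\chi(\omega_X)=\frac{M^n}{n!}\sum_{k=1}^{d-1}k^n.
$$
So $K_X^n=c(n,d)\chi(\omega_X)$.

\subsection{Hypersurfaces}
Let $X\in|M|$ be a smooth ample divisor on an abelian variety of dimension $n+1$. Let $L$ be a divisor on the abelian variety with $L-M$ ample. Then
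$$
h^0_a(L|_X)=\frac{L^{n+1}-(L-M)^{n+1}}{(n+1)!}=\frac1{n!}\int_0^1(L-tM)^nM\,dt.
$$
If instead $M=rL$ with $r\ge1$ an integer, then
$$
h^0_a(L|_X)=\frac{L^{n+1}}{(n+1)!},\qquad\vol(L|_X)=rL^{n+1},\qquad\tau(L|_X)=r.
$$
So both inequalities in Theorem \ref{main}(1) are sharp.

For a smooth hypersurface $X\subset\PP^{n+1}$ of degree $N$, we have $R\sim(N-1)H$ and $\pi_*\CO_X(lH)=\bigoplus_{k=0}^{N-1}\CO(l-k)$. Worpitzky's identity says that $\sum_je_j\,h^0(\PP^n,\CO(m-j))=m_+^n/n!$ for every integer $m$. Hence for $L=lH$ both sides of Theorem \ref{noether} equal $\frac1{n!}\sum_{k=0}^{N-1}(l-k)_+^n$.

\subsection{Contracted divisors}\label{contracted}
One cannot replace $K_a$ by $K_X$ in the integral of Theorem \ref{main}(1). Let $Y$ be a smooth ample divisor in an abelian variety, with $\dim Y=n\ge2$. Let $\sigma\colon X\to Y$ be the blow-up of a point, with exceptional divisor $E$, and put $L=\sigma^*K_Y$. Then $h^0_a(L)=K_Y^n/(n+1)!$, whereas for $0<t<1$,
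$$
\vol(L-tK_X)=\vol\big((1-t)L-t(n-1)E\big)<(1-t)^nK_Y^n.
$$

There is nevertheless an inequality with no correction term for every Albanese map $a$ that is birational onto its image. Let $X$ be smooth, and let $Y$ be the normalization of $a(X)$. Define $\vol(K_Y)$ by the sections of the multiples of the Weil divisor $K_Y$. The pushforward of $K_X-tK_a$ to $Y$ is $(1-t)K_Y$. So $\vol(K_X-tK_a)\le(1-t)^n\vol(K_Y)$ for rational $t\in[0,1]$, and hence for all $t\in[0,1]$. Theorem \ref{main}(1) gives
$$
\vol(K_Y)\ge(n+1)!\,\chi(\omega_X),
$$
whatever the singularities of $Y$.

\section{A question on covers of small degree}\label{question}

Two restrictions in Theorem \ref{geography}(2) come from the method: the absence of contracted divisors and the lower bound on $n$. We know no example showing that either is needed.

\begin{ques}
Let $X$ be a smooth $n$-fold of general type and maximal Albanese dimension. If $\vol(K_X)<c(n,d)\,\chi(\omega_X)$, does the Albanese map of $X$ have a factor of degree less than $d$?
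\end{ques}

When no divisor of the canonical model is contracted, Theorem \ref{geography} gives a positive answer for $d\le3$ and for $n\ge n_0(d)$. For these varieties, the remaining cases would follow from the second assertion of Proposition \ref{noblocks} with $n_0(d)=2$, which is a statement about finite weighted graphs.

\end{document}
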